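\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}
\def\cL{\mathcal L}\def\cB{\mathcal B}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cP{\mathcal P}
\def\sN{\mathsf N}\def\w{\mathrm w}\def\bn{\bar n}\def\hW{\widehat W}\def\hH{\widehat H}
\def\e{\varepsilon}\def\Re{\operatorname{Re}}

\begin{document}
\title{The scaling limit of the area trapping polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The area trapping polymer of Basu, Ganguly and Hammond is the longest increasing path through a planar Poisson process from $(0,0)$ to $(n,n)$ among those that enclose area at least $(\frac12+\alpha)n^2$. It follows a hyperbola to first order, and no exact formula is known for it. We find its scaling limit for every $\alpha\in(0,\frac12)$. The length fluctuates on scale $n^{1/3}$ and the path on scale $n^{2/3}$. After rescaling, they converge jointly to the value and the unique optimizer of a variational problem in the directed landscape, in which a time-weighted length is maximized under one linear constraint. This answers a question of those authors. The proof rests on a family of exponential moments that evolve exactly in the unconstrained model and almost exactly under the constraint.
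\end{abstract}

\section{Introduction and main results}

A random interface that is made to enclose an atypical area may be described at three levels. It has a limit shape, which solves an isoperimetric problem. On small scales it passes from local randomness to global curvature, a transition recorded by the facets of its convex hull. Finally, it fluctuates as a whole about its limit shape. For locally Brownian interfaces all three levels are understood. See \cite{DKS} for the shape and \cite{Ale,Ham,DP} for the facets. Dobrushin and Hryniv \cite{DH} showed that the global fluctuations are those of a Gaussian process conditioned to have integral zero; \cite{DLZ} is a recent study of a related area-tilted model.

Much less is known when the interface is an optimal path in a random medium, as are the isoperimetric circuits of supercritical percolation \cite{BLPR}. Basu, Ganguly and Hammond \cite{BGH} introduced the area trapping polymer as a model for this situation. They found its limit shape and identified the facet exponents $3/4$ and $1/2$. At the third level, they proved that the length is concentrated on scale $n^{1/2+o(1)}$ and that the path is within $o(n)$ of its limit shape. They asked for the true orders of both quantities \cite[Section 1.4, Question 3]{BGH}.

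We answer this question and determine the limit laws. The exponents are $1/3$ and $2/3$, as in the unconstrained model \cite{BDJ,Joh}. The limit is a constrained optimization problem in the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, and is a KPZ counterpart of the Dobrushin--Hryniv process.

The constraint is not a small perturbation of the solvable model. Beyond the scale $n^{3/4}$, curvature moves the polymer further than its own fluctuations do. Adding up estimates for the $n^{1/4}$ nearly straight pieces leaves an error of $n^{1/2}$. We cut the square instead into about $n^{0.52}$ horizontal slabs. In suitable coordinates each slab is an ordinary last passage problem, whose KPZ scaling parameter $\sigma$ changes slightly from one slab to the next. We test the height profile against several auxiliary Poisson lines. The resulting exponential moments are exact eigenfunctions for each slab. A convexity argument shows that they barely feel the changes in $\sigma$, and an inversion formula shows that they determine the limit.

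Several ingredients have a history. With one line, the eigenfunction identity is a form of an identity of Rains \cite{Rains} and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Moving a line across a slab by means of dual points goes back to Ferrari and Martin \cite{FM}. The moments are modelled on the linear evolution underlying the formulas for the KPZ fixed point \cite{MQR,NQR}, and we invert them using Warren's determinant \cite{War}. Brownian lines were used to encode the landscape in \cite{DV2}. Exchanging one short time block at a time is the strategy of Dauvergne and Zhang \cite{DZ}, whose main theorem we also use.

\subsection{Model definitions}
Let $\Pi$ be a rate one Poisson process on $\R^2$. A \emph{path} is an increasing polygonal line whose intermediate vertices lie in $\Pi$. Its length $|\gamma|$ is the number of $\Pi$-points on it, and $L(u,v)$ is the maximal length of a path from $u$ to $v$. For a path from $(0,0)$ to $(n,n)$, let $A(\gamma)$ be the area beneath it. Fix $\alpha\in(0,\frac12)$ and set
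\[
A_0=(\tfrac12+\alpha)n^2,\qquad L_\alpha(n)=\max\{|\gamma|:A(\gamma)\ge A_0\}.
\]
Let $\Gamma_n$ be a maximizer. Our results hold for any choice, including the one made in \cite{BGH}.

Let $c_\alpha>0$ be the constant for which $\psi(x)=(1+c_\alpha)x/(1+c_\alpha x)$ has integral $\frac12+\alpha$ over $[0,1]$. By \cite{BGH}, $\Gamma_n/n$ approaches the graph of $\psi$, and $L_\alpha(n)/n$ approaches $2\w$, where $\w=\sqrt{1+c_\alpha}\,\log(1+c_\alpha)/c_\alpha$. Put
\[
\lambda=\frac{c_\alpha}{\sqrt{1+c_\alpha}},\qquad r(t)=\sqrt{1+c_\alpha}-\lambda t,\qquad
\bn=\frac{2n}{3\lambda},\qquad s_\pm=(1+c_\alpha)^{\pm3/4}.
\]
The inverse $\varphi=\psi^{-1}$ satisfies $\varphi'=r^{-2}$, and $\int_0^1r^{-1}=\w$. Let $X_n(y)$ be the horizontal coordinate of $\Gamma_n$ at height $y$. Define $\pi_n\in C[s_-,s_+]$ by
\[
\pi_n\big(r(t)^{-3/2}\big)=\frac{X_n(nt)-n\varphi(t)}{2\bn^{2/3}},\qquad t\in[0,1].
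\]

Let $\cL$ be the directed landscape and let $f(s)=s^{-1/3}$. For a dyadic mesh $\delta=2^{-m}(s_+-s_-)$, put $t_i=s_-+i\delta$; we call such times \emph{dyadic}. For $\pi\in C[s_-,s_+]$, set
\[
\|\pi\|_\delta=\sum_{i=1}^{2^m}f(t_i)\,\cL\big(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i\big),\qquad
\|\pi\|=\lim_{\delta\to0}\|\pi\|_\delta .
\]
The limit exists in $[-\infty,\infty)$ by Lemma \ref{l:limit}. It is the integral of $s^{-1/3}$ against the landscape length of $\pi$. Finally, let
\[
\cP=\Big\{\pi:\ \pi(s_-)=\pi(s_+)=0,\ \int_{s_-}^{s_+}s^{-5/3}\pi(s)\,ds=0\Big\},\qquad
\cX=\sup_{\pi\in\cP}\|\pi\| .
\]

\subsection{The scaling limit}
\begin{theorem}\label{t:main}
Fix $\alpha\in(0,\frac12)$. Almost surely, $\cX$ is finite and is attained at exactly one $\pi_*\in\cP$. As $n\to\infty$,
\[
\Big(\frac{L_\alpha(n)-2\w n}{\bn^{1/3}},\ \pi_n\Big)\ \Longrightarrow\ (\cX,\pi_*)
\qquad\text{in }\R\times C[s_-,s_+].
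\]
\end{theorem}

Neither component of the limit is degenerate.

\begin{theorem}\label{t:exp}
The law of $\cX$ has unbounded support, and almost surely $\pi_*\not\equiv0$. Hence $L_\alpha(n)$ fluctuates on exactly the scale $n^{1/3}$. Moreover, for each $\e>0$ there is $C$ such that, for large $n$, the Hausdorff distance from $\Gamma_n$ to the graph of $n\psi(\cdot/n)$ lies in $[C^{-1}n^{2/3},Cn^{2/3}]$ with probability at least $1-\e$.
\end{theorem}

\subsection{Open questions and future directions}
We have no formula for the law of $\cX$, and we do not prove convergence of moments. It would be natural to seek a limit for the convex hull on the scale $(n^{3/4},n^{1/2})$. The conjecture of \cite{BGH} on supercritical percolation is not addressed here.

\subsection{Organization of the rest of the article}
Section \ref{s:in} lists the results that we quote. Section \ref{s:dual} sets up the exponential moments, and Section \ref{s:id} uses them to identify the limit of a chain of slabs. Section \ref{s:geo} returns to the constrained model and proves the two theorems. Three lemmas are proved in Section \ref{s:es}. The constants $c,C>0$ may change from line to line.

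\section{Important probability estimates}\label{s:in}

We write $F\circ G(x,z)=\sup_y\{F(x,y)+G(y,z)\}$, and define $h\circ F$ and $F\circ g$ in the same way. We also write
\[
\langle h,g\rangle=\sup_x\{h(x)+g(x)\},\qquad [h]_a=\sup_x\{h(x)+a|x|\}.
\]
A \emph{profile} is an upper semicontinuous map $\R\to[-\infty,\infty)$. It is \emph{supported} in $J$ if it equals $-\infty$ off $J$. Convergence of profiles means local Hausdorff convergence of hypographs, a compact metrizable topology once the value $+\infty$ is allowed. If $h_n\to h$, $g$ is continuous, and $h_n+g$ tends to $-\infty$ at infinity uniformly in $n$, then $\langle h_n,g\rangle\to\langle h,g\rangle$.

\subsection{Moderate deviations}
The law of $L(u,v)$ depends only on the area of the closed rectangle spanned by $u$ and $v$. The tail bounds of \cite{LM,LMR} and a union bound over a fine grid give the following.

\begin{theorem}\label{t:md}
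With probability at least $1-e^{-n^c}$, every rectangle in $[-2n,2n]^2$, with corners $u\preceq v$ and area $t$, satisfies $|L(u,v)-2\sqrt t|\le n^{0.001}(1+t^{1/6})$.
\end{theorem}

\subsection{The directed landscape}
Write $\cL_{s,t}(x,y)=\cL(x,s;y,t)$. By \cite{DOV}, $\cL$ is continuous and translation invariant in law, it is independent over disjoint time intervals, and $\cL_{s,t}\circ\cL_{t,u}=\cL_{s,u}$. For each $q\in\R$, the field $\cL(x+qs,s;y+qt,t)+2q(y-x)+q^2(t-s)$ has the law of $\cL$. By \cite[Corollary 10.7]{DOV}, for $s,t$ in a bounded interval,
\begin{equation}\label{e:shape}
\Big|\cL_{s,t}(x,y)+\frac{(x-y)^2}{t-s}\Big|\le \mathcal C\,(t-s)^{1/4}\log^2(2+|x|+|y|),
\end{equation}
where $\P(\mathcal C>z)\le Ce^{-cz^{3/2}}$. A \emph{slab} with parameter $\sigma$ and duration $\tau$ is a copy of the kernel
\[
S^\sigma_\tau(x,x')=\sigma^{-1}\Big(L\big((2\sigma^2x,0),(\sigma^3\tau+2\sigma^2x',\sigma^3\tau)\big)-2\sigma^3\tau-2\sigma^2(x'-x)\Big),
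\]
which equals $-\infty$ when the two points are not ordered.

\begin{theorem}[{\cite[Theorem 1.7]{DV}}]\label{t:DV}
As $\sigma\to\infty$, Poisson last passage percolation in these coordinates converges in law to $\cL$, uniformly on compact sets. In particular $S^\sigma_\tau\Rightarrow\cL_{0,\tau}$.
\end{theorem}

Let $\mathrm{NW}$ be the set of profiles with finite nonempty rational support and rational values there.

\begin{theorem}[{\cite[Theorem 1.2 and the remark after it]{DZ}}]\label{t:DZ}
Let $\mathcal K_{s,t}$ be random operators on $\mathrm{NW}$, indexed by $s\le t$ in a countable dense subset of an open interval, with $\mathcal K_{s,s}$ the identity. Suppose that:
\begin{enumerate}
\item $\mathcal K_{s,t}h$ has the law of $h\circ\cL_{s,t}$;
\item operators for disjoint intervals are independent;
\item if $s\le u<t$ and $g\le\mathcal K_{s,u}h$, then $\mathcal K_{u,t}g\le\mathcal K_{s,t}h$;
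\item the operators commute with the addition of rational constants.
\end{enumerate}
Then there is a directed landscape with $\mathcal K_{s,t}h=h\circ\cL_{s,t}$ for all $s<t$ and $h\in\mathrm{NW}$.
\end{theorem}

\subsection{The Burke property}
A right-continuous function $B$ is regarded as a kernel, called a \emph{line}, by setting $B(x,z)=B(z)-B(x-)$ for $x\le z$ and $B(x,z)=-\infty$ otherwise.

Consider the strip $\R\times[0,\ell]$. Write $\Pi$ also for the kernel $L((x,0),(z,\ell))$. Let $\sN$ be the counting function of an independent Poisson process on the top edge, with $\sN(0)=0$, and let
\[
G(x,y)=\sup_{z\ge x}\{L((x,y),(z,\ell))-\sN(z-)\},\qquad J_x=G(x,0)-G(x,\ell).
\]
As $y$ decreases, the jump points of $G(\cdot,y)$ follow Hammersley's dynamics. At a point $(x,y)\in\Pi$, the nearest particle to the left, at $x'$ say, moves to $x$. Let $\Pi'$ be the set of these \emph{dual points} $(x',y)$, and let $\sN'$ count the particles at $y=0$.

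\begin{theorem}[\cite{AD,CG}]\label{t:burke}
If $\sN$ has constant rate $\rho$, then $\sN'$ and $\Pi'$ are independent Poisson processes of rates $\rho$ and $1$. The heights at which particles cross a given vertical line form a Poisson process of rate $1/\rho$.
\end{theorem}

We also use the pathwise identity
\begin{equation}\label{e:swap}
\Pi\circ\sN=\sN'\circ\Pi'.
\end{equation}
It suffices to check this for a single point of $\Pi$, because only finitely many moves affect a given interval $[x,z]$. Suppose that the point moves a particle of the configuration $\eta$ from $a'$ to $a$. If $[x,z]$ contains $a$ but not $a'$, both sides equal $\eta[x,z]+1$. In the other three cases both equal $\eta[x,z]$.

\subsection{Brownian last passage percolation}
All Brownian motions have variance $2$ per unit time. For independent driftless $B_i$, the variable $B_1\circ\dots\circ B_k(0,z)/\sqrt{2z}$ has the law of the top eigenvalue of a $k\times k$ GUE matrix \cite{Bar,GTW}. By \cite{LR} and Gaussian concentration,
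\begin{equation}\label{e:gue}
\P\big(|B_1\circ\dots\circ B_k(0,z)-2\sqrt{2kz}|>u\sqrt z\,k^{-1/6}\big)\le Ce^{-cu^{3/2}}.
\end{equation}
Now give each $B_i$ drift $2\theta$. Let $X_1\le\dots\le X_k$ be driven by the $B_i$, with $X_i$ reflected upwards off $X_{i-1}$. By \cite[Section 4]{War}, the transition density from $x$ to $y$ in unit time is
\begin{equation}\label{e:warren}
\det\big[\phi_{i-j}(y_j-x_i-2\theta)\big]_{i,j=1}^k,\qquad
\phi_m(z)=\frac1{2\pi\mathrm i}\int_{\Re u=1}u^{-m}e^{u^2+uz}\,du .
\end{equation}

\section{A duality for chains of slabs}\label{s:dual}

We begin with the class of models to which the constrained problem will be reduced.

\begin{definition}
Fix $C_0$. A \emph{chain at scale $\sigma$} is a sequence of independent slabs $S_j=S^{\sigma_j}_{\tau_j}$, $1\le j\le K$, with
\[
K\le\sigma^{1.6},\qquad C_0^{-1}\le\sigma_j/\sigma\le C_0,\qquad
\sum_j|\sigma_{j+1}-\sigma_j|\le C_0\sigma,\qquad T:=\sum_j\tau_j\le C_0 .
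\]
For a profile $h\le C_0$ supported in $[-C_0,C_0]$, let $\hH_j$ be the restriction of $h\circ S_1\circ\dots\circ S_j$ to $[-\sigma^2,\sigma^2]$.
\end{definition}

Slabs are translation invariant in law, and $S(x,x')$ has the law of $S(-x',-x)$. Thus a chain read backwards is again a chain. We take $\sigma$ large throughout.

Let $\theta\in\R^k$ and $v\in(0,\infty)^k$, and put $\theta'=\theta+v$ and $|v|=\sum v_i$. Call $(\theta,v)$ \emph{separated} if $\theta_{i+1}-\theta_i>10k|v|$ for all $i<k$. Take independent lines
\[
B_i(x)=\sigma^{-1}\big(\sN_i(2\sigma^2x)-2\sigma^2x\big),
\]
where $\sN_i$ is Poisson with rate $e^{\theta_i/\sigma}$ to the left of $0$ and rate $e^{\theta_i'/\sigma}$ to the right. For $\sigma=\infty$, let $B_i$ be Brownian with drifts $2\theta_i$ and $2\theta_i'$ on the two sides. Define
\begin{gather*}
Y_i(H)=\sup_{x\le z_1\le\dots\le z_{i-1}}\Big\{H(x)-B_1(x-)+\sum_{l<i}\big(B_l(z_l)-B_{l+1}(z_l-)\big)\Big\},\\
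U^\sigma(H)=\E\,e^{v\cdot Y(H)},\qquad \omega=\frac13\sum_i(\theta_i'^3-\theta_i^3).
\end{gather*}
The expectation defining $U^\sigma$ is over the lines only.

For a large constant $a$, with $z^-=\max(-z,0)$, put
\[
\Xi=\sup_x\Big\{-B_1(x-)-\frac{a|x|}2\Big\}+\sum_{l<k}\sup_z\Big\{B_l(z)-B_{l+1}(z-)-\frac{az^-}{2k}\Big\}.
\]
On $z\ge0$, the process $\exp\big((\theta'_{l+1}-\theta'_l)(B_l-B_{l+1})\big)$ is a martingale. For separated parameters, the maximal inequality and H\"older's inequality therefore give
\begin{equation}\label{e:Xi}
Y_i(H)\le[H]_a+\Xi,\qquad \E e^{4|v|\Xi}\le C .
\end{equation}
In the other direction, Jensen's inequality gives $U^\sigma(H)\ge\exp\sum_iv_i\sup(H-\E B_i)$. Taking $k=1$ and any $a,v>0$, we obtain
\begin{equation}\label{e:jensen}
e^{v[H]_a}\le U^\sigma_{\theta=a}(H)+U^\sigma_{\theta'=-a}(H).
\end{equation}

The next two lemmas drive the whole argument. They are proved in Section \ref{s:es}.

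\begin{lemma}\label{l:eigen}
For every profile $H$,
\[
\E\,U^\sigma(H\circ S^\sigma_\tau)=\exp\Big(2\sigma^3\tau\sum_i\Big[\sinh\frac{\theta_i'}\sigma-\sinh\frac{\theta_i}\sigma-\frac{v_i}\sigma\Big]\Big)\,U^\sigma(H).
\]
The exponent equals $\tau(\omega+O(\sigma^{-2}))$.
\end{lemma}

\begin{lemma}\label{l:kick}
Let $R=\sigma^{0.0005}$ and let $(\theta,v)$ be separated. Suppose that $\sigma_1,\sigma_2\in[\sigma/C_0,C_0\sigma]$ and $|\sigma_1-\sigma_2|\le\sigma^{-0.6}$. Then, uniformly over profiles $H$ supported in $[-R,R]$,
\[
U^{\sigma_2}(H)=\big(1+O(\sigma^{-1.64})\big)\,U^{\sigma_1}(H).
\]
For $k=1$ the estimate is uniform in $v\in(0,1]$.
\end{lemma}

Say that a random profile $H$ is a \emph{$T$-step from $h$} if $\E U^\infty(H)=e^{T\omega}U^\infty(h)$ for all $k$ and all separated $(\theta,v)$.

\begin{proposition}\label{p:chain}
The following hold for every chain.
\begin{enumerate}
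\item For each $a$, we have $\P(\max_j[\hH_j]_a>z)\le Ce^{-z}+e^{-\sigma^c}$.
\item If $\sigma\to\infty$ while $h$ and $T$ converge, then every subsequential limit in law of $\hH_K$ is a $(\lim T)$-step from $\lim h$.
\item Let $1\le t\le\sigma^{0.0001}$. With probability at least $1-C/t$, there are $x_0=0,x_1,\dots,x_K$ such that all the $x_j$, and all the partial sums of the $S_j(x_{j-1},x_j)$, lie in $[-t,t]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first confine the evolution. Let $H_0=h$ and $H_j^+=H_{j-1}\circ S_j$, and let $H_j$ be the restriction of $H_j^+$ to $[-R,R]$. Passing from $\sigma_j$ to $\sigma_{j+1}$, for all $j$, takes $O(\sigma^{1.6})$ applications of Lemma \ref{l:kick} in total. Thus, with $\mathcal F_j$ generated by the first $j$ slabs,
\begin{equation}\label{e:mart}
\E\big[U^{\sigma_{j+1}}(H_{j+1}^+)\mid\mathcal F_j\big]=e^{\tau_{j+1}\omega+O(\e_j)}\,U^{\sigma_j}(H_j),
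\end{equation}
where the $\e_j$ are deterministic and sum to $O(\sigma^{-0.04})$. Since $H_j\le H_j^+$, the sequence $U^{\sigma_j}(H_j^+)$ is a supermartingale up to bounded deterministic factors. By \eqref{e:jensen} and the maximal inequality,
\begin{equation}\label{e:tube}
\P\big(\max_j[H_j^+]_a>z\big)\le C_{a,v}\,e^{-vz}\qquad\text{for all }a,v>0 .
\end{equation}

(1) We may take $a\ge1$. Apply \eqref{e:tube}, with slope $2a$ and $z=\sqrt R$, to the original evolution. Apply it also to the evolutions restarted after any slab from the zero function on a unit cell of $[-2\sigma^2,2\sigma^2]$, with the confining interval recentred on that cell. All these bounds hold with probability at least $1-e^{-\sigma^c}$. A sequence $(x_j)$ of finite weight can move left by only $O(\sigma)$ in total, so these cells suffice.

Cut such a sequence at its successive exits from the confining intervals. The first piece, if it ends in an exit at $x$, has weight at most $-R/2-a|x|$. Each later completed piece with displacement $d$ has weight at most $-a|d|$, and the last piece has weight at most $\sqrt R+2a-a|d|$. Hence
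\begin{equation}\label{e:untube}
H_j(x)\le\hH_j(x)\le\max\big(H_j(x),\,-R/3-a|x|\big),
\end{equation}
and (1) follows.

(2) If $Y_i(H_j^+)>Y_i(H_j)$, then $Y_i(H_j^+)\le[H_j^+]_{2a}-aR+\Xi$. By \eqref{e:Xi} and \eqref{e:tube}, the mean of $U^{\sigma_j}(H_j^+)-U^{\sigma_j}(H_j)$ is at most $Ce^{-R\min v_i}$. So \eqref{e:mart} gives
\begin{equation}\label{e:mean}
\E U^{\sigma_K}(H_K)=e^{T\omega}U^{\sigma_1}(h)+O\big(\sigma^{-0.04}+Ke^{-R\min v_i}\big).
\end{equation}
By \eqref{e:untube}, $H_K$ and $\hH_K$ have the same limits. The lines converge by Donsker's theorem. The linear decay in \eqref{e:tube} and the negative drift of $B_l-B_{l+1}$ localize the suprema defining the $Y_i$. Finally, \eqref{e:Xi} and \eqref{e:tube} give uniform integrability. We may therefore pass to the limit in \eqref{e:mean}.

(3) Let $h$ be zero at $0$ and $-\infty$ elsewhere. Take $k=1$, $\theta=0$ and $v=1/t$, so that $U^{\sigma_1}(h)=1$ and $\omega\ge0$. With $Y=Y_1(H_K)$, equation \eqref{e:mean} gives $\E e^{vY}\ge1-C/t$. The upper tail of $Y$ is uniformly exponential, so $\E(e^{vY}-1)^+\le C/t$. It follows that $\P(Y<-t)\le C/t$.

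Suppose that $Y\ge-t$, $[H_K]_{2a}\le t$ and $\Xi\le t$. Then $H_K(x)\ge-Ct$ for some $|x|\le Ct$. Consider an optimal sequence ending at $x$. By (1), its weight up to any index $j$ is at most $t-|x_j|$, except with probability $C/t$. By (1) for the reversed chain, started from each of $O(t)$ cells, its weight after index $j$ is at most $t$, with a similar exception. These bounds place all positions and partial sums in $[-Ct,Ct]$. It remains to rescale $t$.
\end{proof}

By Theorem \ref{t:DV} and part (2) for a single slab, $h\circ\cL_{0,T}$ is a $T$-step from $h$.

\section{Identifying the limit of a chain}\label{s:id}

This section shows that the changes of parameter along a chain leave no trace in the limit.

\begin{proposition}\label{p:fp}
Consider chains with $\sigma\to\infty$ and $\max_j\tau_j\to0$, whose durations converge to $T>0$ and whose initial profiles converge to $h$. Then $\hH_K\Rightarrow h\circ\cL_{0,T}$.
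\end{proposition}

The proof has three steps. We first build from many Brownian lines a kernel $\cB$ that is close to the identity and commutes with $\cL$. We then show that two $\delta$-steps from the same profile are almost indistinguishable once $\cB$ has been applied. Finally we replace the chain by $\cL$, one block of duration $\delta$ at a time.

\subsection{An approximate identity}
For small $\delta>0$, set
\[
k=\lfloor\delta^{-1/30}\rfloor,\qquad D=k^{1/100},\qquad P=10D,\qquad \theta_*=-\sqrt{k/(2P)}.
\]
Take $k$ independent Brownian lines of constant drift $2\theta_*$, and let
\[
\cB(x,y)=B_1\circ\dots\circ B_k(x,y+P)-\sqrt{2kP}.
\]
With probability at least $1-e^{-k^c}$, for all $x\le y+P$,
\begin{equation}\label{e:B}
\Big|\cB(x,y)+\sqrt{2k/P}\,\big(\sqrt{P+y-x}-\sqrt P\big)^2\Big|\le k^{-1/20}(1+|x|+|y|).
\end{equation}
To see this, apply \eqref{e:gue} on a grid of mesh $k^{-10}$ with $u=ck^{0.11}(1+|x|+|y|)^{1/2}$, and interpolate using the modulus of continuity of the lines. The same argument shows that \eqref{e:B} holds almost surely with a random constant on the right.

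By \eqref{e:swap} and Theorem \ref{t:burke}, a slab commutes in law with a Poisson line of constant rate. Let $\sigma\to\infty$. Proposition \ref{p:chain}(1) and its reversal keep the intermediate point tight, so $\cL_{0,t}$ commutes in law with a Brownian line. Hence, for independent factors,
\begin{equation}\label{e:comm}
\cL_{0,t}\circ\cB\overset d=\cB\circ\cL_{0,t}.
\end{equation}

Fix a Lipschitz function $g$ with $g(y)\le C-|y|$. Fix also a continuous nondecreasing $\chi$, with values in $[0,1]$, that vanishes near $-\infty$. For $t\in[0,T]$ put
\[
u_t(H)=\E\,\chi\big(\langle H,\cB\circ\cL_{0,t}\circ g\rangle\big),
\]
where $\cL_{0,0}$ is the identity. By \eqref{e:comm}, $\E u_t(h\circ\cL_{0,\delta})=u_{t+\delta}(h)$. By \eqref{e:shape} and \eqref{e:B}, except with probability $\delta^3$,
\begin{equation}\label{e:G}
\cL_{0,t}\circ g(y)\le\sqrt D-|y|/2,\qquad \cB\circ\cL_{0,t}\circ g(x)\le2\sqrt D+|x|/2 .
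\end{equation}

\subsection{Comparing two steps}
\begin{lemma}\label{l:inv}
Let $h\le D$ be supported in $[-D,D]$, and let $H,H'$ be $\delta$-steps from $h$. If $\delta$ is small, then $|\E u_t(H)-\E u_t(H')|\le\delta^2$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
\emph{Tails.} Use the one-line moments with $v=1$ and either $\theta=a$ or $\theta'=-a$. Jensen's inequality, as in \eqref{e:jensen}, gives
\begin{equation}\label{e:T}
\E\exp\sup_x\{H(x)+2a(|x|-D)\}\le\exp\big(CD+\delta(a+1)^2\big),\qquad a\ge0 .
\end{equation}
Similarly, $[H]_a$ has all positive exponential moments for every $a$.

\emph{A holomorphic transform.} Take $k$ Brownian lines with constant drifts $2\theta_i$. Let $q_0=D+1$. For $q\in q_0+\{0,1,\dots\}$ and $z\ge q$, set
\[
X^q_i(z)=H|_{[-q,q]}\circ B_1\circ\dots\circ B_i(z).
\]
As a function of $z$, this is a system of reflected Brownian motions. With $\theta'=\theta+v$, define
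\[
b(x)=\det\Big[e^{(\theta_j'-\theta_i)x_i}\prod_{l>i}(\theta_j'-\theta_l)\Big]_{i,j=1}^k,\qquad
\kappa=\sum_i(\theta_i'^2-\theta_i^2),
\]
with $b=0$ at $-\infty$. Then $\sum_i(\partial_i^2+2\theta_i\partial_i)b=\kappa b$. Also $\partial_ib=0$ when $x_i=x_{i-1}$, since two rows become proportional. By It\^o's formula,
\[
F_q(\theta,v)=e^{-z\kappa}\,\E\,b(X^q(z))
\]
does not depend on $z\ge q$. Girsanov's formula extends $F_q$ holomorphically to the convex domain of complex $(\theta,v)$ with $s:=\sum\Re v_i>0$.

Let $O$ be the sum of the oscillations of the lines on $[-q-1,q+1]$. Each $X^q_i(q+1)$ is within $O$ of $\sup_{[-q,q]}H$, and likewise for $X^{q+1}_i(q+1)$. If these two vectors differ, then all their coordinates are at most $\sup_{|x|>q}H+3O$. Since $|b(x)|\le C\exp(sx_1+C(x_k-x_1))$, we obtain, locally uniformly in $(\theta,v)$,
\begin{equation}\label{e:incr}
|F_{q+1}-F_q|\le e^{Cq}\,\E\exp\big(s\sup\nolimits_{|x|>q}H\big).
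\end{equation}
Thus $F_q$ converges to a holomorphic function $F$.

Let $(\theta,v)$ be real and separated. Write $b(x)=e^{v\cdot x}\varrho(x)$ and use $e^{v\cdot B(z)-z\kappa}$ to change the drifts on $[0,z]$ to $2\theta'$. Then $X^q_i(z)-B_i(z)$ increases to $Y_i(H|_{[-q,q]})$ as $z\to\infty$, and the gaps between the $X_i^q$ diverge. Since $\theta'$ is increasing, the rearrangement inequality shows that $\varrho$ is bounded. It also shows that only the diagonal term of the determinant survives in the limit. Dominated convergence, followed by $q\to\infty$, gives
\[
F=\prod_{i<l}(\theta_i'-\theta_l)\ \E U^\infty(H).
\]
So $H$ and $H'$ have the same $F$ on an open set of real parameters, and hence on the whole domain.

\emph{Inversion.} Now take every $\theta_i=\theta_*$, so that $b(x)=\det[v_j^{k-i}e^{v_jx_i}]$. Let $v$ lie on the contour
\[
\Re v_1=\dots=\Re v_{k-1}=-1,\qquad \Re v_k=k,
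\]
on which $s=1$. If $\max|v_j|\le k^4$, the factor $e^{Cq}$ in \eqref{e:incr} is at most $\exp(Ck^{11}q)$, with $C$ absolute. By \eqref{e:T} with $a=\delta^{-1/2}\ge k^{15}$, we get $|F-F_{q_0}|\le e^{-k^{15}}$. Thus the values of $\E b(X^{q_0}(q_0))$ for $H$ and $H'$ differ by at most $e^{-k^{14}}$. On the whole contour, \eqref{e:T} with $a=0$ bounds each of them by $\exp(Ck^3D)\prod_j(1+|v_j|)^k$.

In \eqref{e:warren}, use one integration variable $u=-v_j$ for each column $j$. The last column has no pole, so its contour may be moved. The density of $X=X^{q_0}(q_0+1)$ at $y\in\R^k$ is therefore
\[
\frac1{(2\pi\mathrm i)^k}\int\E\,b(X^{q_0}(q_0))\ \prod_jv_j^{\,j-k}e^{v_j^2+2\theta_*v_j-v_jy_j}\,dv .
\]
For $y$ in the cube $Q=[-k^2,k^2]^k$, the product has modulus at most $\exp(Ck^3-|\operatorname{Im}v|^2)$. Splitting the integral at $\max|v_j|=k^4$, we see that the densities for $H$ and $H'$ differ by at most $e^{-k^6}$ on $Q$.

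\emph{Conclusion.} The argument of $\chi$ in $u_t(H)$ is the supremum of $H(x)+\cB(x,y)+\cL_{0,t}\circ g(y)$. Except with probability $O(\delta^3)$, the bounds \eqref{e:B} and \eqref{e:G} hold, $O\le k^2/2$ for $q=q_0$, and
\[
H(x)\le k^{1/4}-2\delta^{-1/2}(|x|-D)^+\quad\text{for all }x.
\]
On this event, $\chi$ vanishes on the contribution of $|x|>q_0$. It also vanishes on the contribution of pairs with $|x|\le q_0$ and $y+P<q_0+1$, because then $P+y-x\le P/4$ and \eqref{e:B} costs at least $\sqrt{kP}/4$.

The remaining supremum is a function of $X$, the increments of the lines to the right of $q_0+1$, and $\cL$. If $X\notin Q$, then $\sup_{[-q_0,q_0]}H\le-k^2/2$, and $\chi$ vanishes again. So $\E u_t(H)$ is within $O(\delta^3)$ of $\E[\Psi(X);X\in Q]$, for a function $0\le\Psi\le1$ that does not depend on $H$. The density bound completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fp}]
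Let $\delta=T/m$. Split the chain into $m$ blocks, each of duration $\delta+o(1)$. Let $\iota:\R\to[-\infty,0]$ be continuous, zero on $[-D+1,D-1]$, and $-\infty$ off $(-D,D)$. Put $H^*=\min(H,D)+\iota$. Let $H_{(0)}$ be the initial profile, and obtain $H_{(i+1)}$ by running the next block from $H_{(i)}^*$.

By Proposition \ref{p:chain}(1), $[H_{(i)}]_2\le\sqrt D$ except with probability $\delta^3$, once $\sigma$ is large. With \eqref{e:G}, this gives
\[
|\E u_t(H_{(i)})-\E u_t(H_{(i)}^*)|\le2\delta^3 .
\]
The profiles $h'\le D$ supported in $[-D,D]$ form a compact set. The function $u_t$ is continuous along sequences on which $[\,\cdot\,]_2$ is bounded. So Proposition \ref{p:chain}(2) and Lemma \ref{l:inv} give
\[
\limsup_{\sigma\to\infty}\ \sup_{h'}\big|\E u_t(h'\circ\text{block})-u_{t+\delta}(h')\big|\le\delta^2 .
\]
Summing over the blocks, $\limsup|\E u_0(H_{(m)})-u_T(h)|\le C\delta$.

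Now let $\delta\to0$. By \eqref{e:B}, with probability tending to one, $|\cB\circ g(x)-g(x)|\le Ck^{-1/20}(1+|x|)$ for all $x$. By \eqref{e:comm}, $u_T(h)$ therefore tends to $\E\chi(\langle h\circ\cL_{0,T},g\rangle)$. Proposition \ref{p:chain}(1) and its reversal show that, with probability tending to one, a sequence affected by the cutoffs and ending in a given compact set has weight below $-D$. Hence $\E u_0(H_{(m)})$ approximates $\E\chi(\langle\hH_K,g\rangle)$.

We conclude that $\E\chi(\langle\hH_K,g\rangle)\to\E\chi(\langle h\circ\cL_{0,T},g\rangle)$ for all $\chi$ and $g$. Letting $g$ decrease to step functions, we see that these quantities determine the joint law of the suprema of a limiting profile over compact intervals. They thus determine its law.
\end{proof}

\section{The constrained geodesic}\label{s:geo}

We first express the constrained problem in terms of a chain. We then show how to steer a path so that it meets the area constraint almost exactly. This is needed because an excess area of $n^{4/3}$ already costs $n^{1/3}$ in length, whereas areas fluctuate on the scale $n^{5/3}$.

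\subsection{Reduction to a chain}
Let $K=\lceil n^{0.52}\rceil$ and $\ell=n/K$. Slab $j$ lies between heights $(j-1)\ell$ and $j\ell$. Put
\[
r_j=\sqrt{r(\tfrac{j-1}K)\,r(\tfrac jK)},\quad f_j=r_j^{1/2},\quad \sigma_j=f_j\bn^{1/3},\quad
\tau_j=\ell r_j^{-5/2}/\bn,\quad s_j=r(\tfrac jK)^{-3/2}.
\]
Then $\ell/r_j^2$ is exactly the increment of $n\varphi(\cdot/n)$ across slab $j$. Also $\tau_j=s_j-s_{j-1}+O(K^{-2})$ and $f_j=f(s_j)+O(K^{-1})$.

A \emph{curve} $\gamma$ is an increasing polygonal line with arbitrary vertices, written as $x=X(y)$. Set
\begin{gather*}
\xi(y)=X(y)-n\varphi(y/n),\qquad \xi_j=\xi(j\ell),\qquad x_j=\xi_j/(2\bn^{2/3}),\\
w_j=\#\{\Pi\text{-points of $\gamma$ in slab }j\}-r_j\big(X(j\ell)-X((j-1)\ell)\big)-\ell/r_j,\\
W=\sum_jw_j,\qquad \hW(j,j')=\sum_{j<i\le j'}w_i/\sigma_i,\qquad I=\ell\sum_j\xi_j .
\end{gather*}
Apply the area-preserving map $(x,y)\mapsto(r_jx,y/r_j)$ to slab $j$. This shows that the maximum of $w_j/\sigma_j$, as a function of $(x_{j-1},x_j)$, is a slab $S^{\sigma_j}_{\tau_j}$. These slabs form a chain at scale $\bn^{1/3}$. Let $M_n(x,s;y,t)$ be the composition of those with $s<s_j\le t$. The definitions extend to a slightly larger range of $j$, and so to an open time interval containing $[s_-,s_+]$.

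Since $f_j$ decreases, summation by parts gives a combination with positive coefficients:
\begin{equation}\label{e:parts}
\bn^{-1/3}\sum_{j<i\le j'}w_i=f_{j'}\hW(j,j')+\sum_{j<i<j'}(f_i-f_{i+1})\,\hW(j,i).
\end{equation}

\begin{lemma}\label{l:disc}
On the event of Theorem \ref{t:md}, every curve from $(0,0)$ to $(n,n)$ satisfies
\[
|\gamma|-2\w n=W+\lambda I/n+O(1),\qquad |A(\gamma)-A_0+I|\le C\big(n^{1.321}+n^{0.64}W^-\big),
\]
and the oscillation $\Delta_j$ of $\xi$ in slab $j$ is at most $C\ell^{1/3}(Cn^{0.001}\ell^{1/3}-w_j)$. If $\gamma$ has a $\Pi$-point in every slab, the area bound also holds with $A(\gamma)$ replaced by the area under the path through its $\Pi$-points.
\end{lemma}

\begin{proof}
The first identity follows from summation by parts, using $\sum\ell/r_j=\w n+O(1)$ and $r_{j+1}-r_j=-\lambda/K+O(K^{-3})$.

Split the part of $\gamma$ in slab $j$ at any point. The two pieces span rectangles with sides $a_i\times b_i$, where $b_1+b_2=\ell$. Theorem \ref{t:md} gives
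\[
w_j\le-\sum_{i=1,2}\big(\sqrt{r_ja_i}-\sqrt{b_i/r_j}\big)^2+Cn^{0.001}(\ell+\Delta_j)^{1/3}.
\]
Within a slab, $n\varphi(\cdot/n)$ is affine up to $O(1)$. So for a suitable splitting point the sum is at least $c\Delta_j^2/(\Delta_j+\ell)-C$. This gives the bound on $\Delta_j$.

Next, $A(\gamma)-A_0=-\int\xi$, which differs from $-I$ by at most $\ell\sum\Delta_j$. If every slab contains a point of $\gamma$, then passing to the path through these points changes $\xi$ in slab $j$ by at most $C(1+\Delta_{j-1}+\Delta_j+\Delta_{j+1})$. Summing the bound on $\Delta_j$ completes the proof.
\end{proof}

We need two a priori bounds. Let $\Lambda_n$ be the least number such that all curves from $(0,0)$ to $(n,n)$ satisfy $\hW(0,j)+|x_j|\le\Lambda_n$ and $\hW(j,K)\le\Lambda_n$ for all $j$. By Proposition \ref{p:chain}(1), $\Lambda_n$ is tight. By \eqref{e:parts}, $W\le C\Lambda_n\bn^{1/3}$, and
\begin{equation}\label{e:bdd}
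W\ge-z\bn^{1/3}\quad\Longrightarrow\quad\max_j\big(|\hW(0,j)|+|x_j|\big)\le C(\Lambda_n+z)\qquad(z\ge0).
\end{equation}
An empty slab has $w_j\le-c\ell$, and $\ell\gg n^{1/3}$. So, for bounded $z$ and $\Lambda_n$, a curve as in \eqref{e:bdd} has no empty slab when $n$ is large. Lemma \ref{l:disc} then shows that
\begin{equation}\label{e:feas}
W\ge-z\bn^{1/3}\ \text{ and }\ I=-n^{1.33}+O(n^{1.2})\quad\Longrightarrow\quad L_\alpha(n)\ge2\w n+W-O(n^{0.33}).
\end{equation}

For the second bound, fix a dyadic mesh $\delta$ and an integer $\Lambda$. Consider pieces of curves in $[0,n]^2$ that lie within one interval $[t_{i-1},t_i]$, and that either start at time $t_{i-1}$ or end at time $t_i$ at a position in $[-\Lambda,\Lambda]$. Let $\Theta_n(\delta,\Lambda)\ge0$ be the least number such that every such piece satisfies
\begin{equation}\label{e:mod}
\hW(j,j')\le\Theta_n(\delta,\Lambda)-\delta^{-1/4}|x_{j'}-x_j| .
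\end{equation}
Since $S^\sigma_\tau(x,x')=\delta^{1/3}S^{\delta^{1/3}\sigma}_{\tau/\delta}(\delta^{-2/3}x,\delta^{-2/3}x')$, each interval rescales to a chain. Apply Proposition \ref{p:chain}(1) forwards and backwards from $O(\delta^{-5/3})$ cells. For small $\delta$ this gives
\begin{equation}\label{e:Theta}
\limsup_n\P\big(\Theta_n(\delta,\Lambda)>\delta^{1/4}\big)\le\delta .
\end{equation}

\subsection{Steering}
\begin{lemma}\label{l:steer}
Fix $\Lambda,t\ge1$. Let $M=(j_1-j_0)\ell$ be of order $n$, and let $|\xi|\le\Lambda M^{2/3}$ and $|e|\le\Lambda M^{5/3}$. For large $n$, with probability at least $1-C/t$, there is a curve across the slabs $j_0<j\le j_1$ with
\[
\xi_{j_0}=\xi,\qquad\xi_{j_1}=0,\qquad\Big|\ell\sum\xi_j-e\Big|\le Cn^{1.2},
\]
for which both $\sum w_j$ and $\sum w_j/f_j$ are at least $-C(\Lambda^2+t^2)M^{1/3}$. Here $C$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
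First consider a stretch of height $m\ge cn^{0.6}$, a starting point, and a small slope $\vartheta$. Define $\tilde r_j$ by $\tilde r_j^{-2}=r_j^{-2}+\vartheta$. Let $\tilde w_j$ be the corresponding weights. Let $\tilde\xi_j$ be the deviation of $\xi_j$ from the affine function of slope $\vartheta$ through the starting point. Then
\[
w_j=\tilde w_j+(\tilde r_j-r_j)(\tilde\xi_j-\tilde\xi_{j-1})-\ell(\tilde r_j-r_j)^2/(\tilde r_j^2r_j).
\]
The modified slabs form a chain at scale $m^{1/3}$. Let $1\le t'\le\log^3n$. By Proposition \ref{p:chain}(3) and summation by parts, with probability at least $1-C/t'$ there is a curve with $|\tilde\xi_j|\le2t'm^{2/3}$ along which the partial sums of $w_j$, and of $w_j/f_j$, are
\[
O\big(t'm^{1/3}+|\vartheta|t'm^{2/3}+\vartheta^2m\big).
\]

We proceed in stages $i=0,1,\dots$. At stage $i$ the remaining height is $M_i\approx2^{-i}M$. We cross two stretches of height about $M_i/4$, with $t'=t(i+1)^2$. Their slopes are chosen so that, if $\tilde\xi$ vanished, the curve would finish the stage with $\xi_j=0$ and with accumulated sum $\ell\sum\xi_j=e$. This is a nondegenerate pair of linear equations.

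The errors left by stage $i$ are $O(t'M_i^{2/3})$ in position and $O(t'M_i^{5/3})$ in the sum. So the slopes are $O(\Lambda M^{-1/3})$ at stage $0$, and $O(t(i+1)^2M_i^{-1/3})$ at stage $i\ge1$. Each stretch uses fresh slabs. The failure probabilities sum to $O(1/t)$, and the costs sum to $O((\Lambda^2+t^2)M^{1/3})$.

Stop when $M_i<n^{0.6}$, and finish with an unconstrained geodesic to the target point. On this last piece $r_j$ varies by $O(n^{-0.4})$. By Theorem \ref{t:md}, the piece costs $O(n^{0.25})$ in either weight. It changes $\ell\sum\xi_j$ by $O(n^{1.2})$.
\end{proof}

\subsection{Convergence to the directed landscape}
\begin{proposition}\label{p:DL}
Every sequence of values of $n$ has a subsequence along which the environments may be coupled with $\cL$ so that, almost surely, for all dyadic $s<t$:
\begin{enumerate}
\item $M_n(x,s;y,t)\to\cL(x,s;y,t)$ for all rational $x,y$;
\item $\limsup M_n(x_n,s;y_n,t)\le\cL(x,s;y,t)$ whenever $x_n\to x$ and $y_n\to y$.
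\end{enumerate}
Any given countable family of tight statistics may be assumed to converge in the same coupling.
\end{proposition}

\begin{proof}
Let $h$ range over $\mathrm{NW}$ and the zero functions on compact rational intervals. By compactness and Skorokhod's theorem, we may assume that the profiles $h\circ M_n(\cdot,s;\cdot,t)$ converge almost surely, to $\mathcal K_{s,t}h$ say, and that their values at rational points converge in $[-\infty,\infty]$. By Proposition \ref{p:fp}, $\mathcal K_{s,t}h$ has the law of $h\circ\cL_{s,t}$.

The limiting value at a rational $y$ is at most $\mathcal K_{s,t}h(y)$. For a lower bound, maximize the profile at time $t-\e$ over $[y-\e^{2/3},y+\e^{2/3}]$, and steer from the maximizer to $y$ by a translate of Lemma \ref{l:steer}. The cost tends to zero in probability as $\e\to0$. By Proposition \ref{p:fp} and the continuity of $\cL$, the limiting value is stochastically at least $h\circ\cL_{s,t}(y)$. It therefore equals $\mathcal K_{s,t}h(y)$ almost surely.

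This pointwise convergence gives the third hypothesis of Theorem \ref{t:DZ}, and the other hypotheses are immediate. So there is a landscape for which (1) holds. If $h$ is zero on a rational interval, then $\mathcal K_{s,t}h\ge h\circ\cL_{s,t}$ by (1). The two sides have the same law, so they are equal. Shrinking the interval gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We collect the facts that we need about the limit problem. They are proved in Section \ref{s:es}. For an interval $J$ with dyadic endpoints, $\|\pi\|_J$ denotes the weighted length over $J$.

\begin{lemma}\label{l:limit}
Almost surely the following hold.
\begin{enumerate}
\item For every continuous $\pi$, the limits $\|\pi\|_J$ exist in $[-\infty,\infty)$.
\item If $\pi(s_+)=0$ and $\|\pi\|>-\infty$, then $\pi(s)=o((s_+-s)^{1/2})$ as $s\to s_+$, and $\liminf\|\pi\|_{[s_-,s_+-\e]}\ge\|\pi\|$ as the dyadic mesh $\e$ tends to $0$.
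\item $\cX<\infty$, and if $\cX>-\infty$ there is at most one maximizer.
\end{enumerate}
\end{lemma}

Let $\cY_n=\bn^{-1/3}(L_\alpha(n)-2\w n)$. Apply Lemma \ref{l:steer} across all the slabs, with $\xi=0$ and $e=-n^{1.33}$. By \eqref{e:feas}, $\cY_n$ is tight from below. Since $A(\Gamma_n)\ge A_0$, Lemma \ref{l:disc} gives
\begin{equation}\label{e:up}
\bn^{1/3}\cY_n\le W(\Gamma_n)+Cn^{0.321}+Cn^{-0.36}W(\Gamma_n)^- .
\end{equation}
So $\cY_n$ is tight.

Work in the coupling of Proposition \ref{p:DL}, with $\cY_n\to\cY$ and with $\Lambda_n$ and all the $\Theta_n(\delta,\Lambda)$ convergent. By \eqref{e:Theta} and the Borel--Cantelli lemma, for each $\Lambda$ we have $\lim_n\Theta_n(\delta,\Lambda)\le\delta^{1/4}$ for all small dyadic $\delta$. The event of Theorem \ref{t:md} holds for all large $n$.

\emph{Step 1: upper bound.} By \eqref{e:up}, $\liminf\bn^{-1/3}W(\Gamma_n)\ge\cY$. By \eqref{e:bdd}, the positions and partial sums $\hW$ of $\Gamma_n$ are bounded. Apply \eqref{e:mod} to the two parts into which any index divides an interval $[t_{i-1},t_i]$. This shows that $x_j$ oscillates by $O(\delta^{1/4})$ on that interval. Oscillations within slabs are $o(n^{2/3})$ by Lemma \ref{l:disc}. Hence $(\pi_n)$ is precompact.

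Let $\pi$ be a limit point. The first identity in Lemma \ref{l:disc} gives $I(\Gamma_n)=O(n^{4/3})$. On the other hand,
\[
\frac{I}{2\bn^{5/3}}=\sum_j\tau_jr_j^{5/2}x_j\longrightarrow\int s^{-5/3}\pi(s)\,ds .
\]
Thus $\pi\in\cP$. In \eqref{e:parts}, use \eqref{e:mod} to bound each partial sum by its value at the preceding time $t_i$ plus $\Theta_n$. Proposition \ref{p:DL}(2) then gives $\cY\le\|\pi\|_\delta+C\delta^{1/4}$. Letting $\delta\to0$, we find that
\begin{equation}\label{e:step1}
\cY\le\|\pi\|\le\cX .
\end{equation}

\emph{Step 2: lower bound.} Fix $\zeta>0$ and a dyadic mesh $\e$, and put $s'=s_+-\e$. Let $\cX(\e,\zeta)$ be the supremum of $\|\pi\|_{[s_-,s']}$ over continuous $\pi$ with
\[
\pi(s_-)=0,\qquad|\pi(s')|<\zeta\e^{1/2},\qquad\Big|\int_{s_-}^{s'}s^{-5/3}\pi\Big|<\zeta\e^{3/2}.
\]
By Lemma \ref{l:limit}(2), $\liminf_{\e\to0}\cX(\e,\zeta)\ge\cX$. Let $\cX_n(\e,\zeta)$ be the supremum of $\bn^{-1/3}\sum w_j$ over curves from the origin to time $s'$ whose final position $x_j$ and sum $I/(2\bn^{5/3})$ obey the same two bounds. We claim that
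\begin{equation}\label{e:claim}
\liminf_n\cX_n(\e,\zeta)\ge\cX(\e,\zeta).
\end{equation}

Take an admissible $\pi$ of finite weighted length, and a small dyadic $\delta$. Choose rational points $y_i$ very close to $\pi(t_i)$, with $y_0=0$, and put $\cL_i=\cL(y_{i-1},t_{i-1};y_i,t_i)$. By \eqref{e:shape}, $\cL_i\le C\delta^{1/4}$. Since $\sum f(t_i)\cL_i$ is bounded below, $\sum\cL_i^-\le C\delta^{-3/4}$. Here $C$ may depend on $\cL$ and $\pi$.

Join the points $y_i$ by curves attaining $M_n$. By Proposition \ref{p:DL}(1), the $i$th curve has $\hW\to\cL_i$. By \eqref{e:mod}, for large $n$ its partial sums are at least $\cL_i-2\delta^{1/4}$, and its oscillation is at most $C\delta^{1/4}(\delta^{1/4}+\cL_i^-)$. By \eqref{e:parts}, the joined curve has
\[
\bn^{-1/3}\sum w_j\ge\sum f(t_i)\cL_i-C\delta^{1/4}-o(1).
\]
Its oscillations alter $I/(2\bn^{5/3})$ by $O(\delta^{1/2})$. Letting $\delta\to0$ proves \eqref{e:claim}.

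Now choose a curve that nearly attains $\cX_n(\e,\zeta)$, using only the slabs before time $s'$. Complete it by Lemma \ref{l:steer}, with $M$ of order $\e n$ and $\Lambda=1+C\zeta\e^{-1/6}$, so that the total $I$ is $-n^{1.33}+O(n^{1.2})$. By \eqref{e:feas} and \eqref{e:claim},
\[
\P\big(\cY\ge\cX(\e,\zeta)-C\zeta^2-Ct^2\e^{1/3}\big)\ge1-C/t .
\]
Let $\e\to0$, then $t\to\infty$ and $\zeta\to0$. This gives $\cY\ge\cX$ almost surely.

With \eqref{e:step1}, we conclude that $\cY=\cX$ is finite and that every limit point of $\pi_n$ is a maximizer. By Lemma \ref{l:limit}(3), $\pi_n\to\pi_*$. The initial sequence was arbitrary, so the theorem follows.\qed

\subsection{Proof of Theorem \ref{t:exp}}
The variable $\cL(0,0;0,1)$ has the GUE Tracy--Widom law, whose mean is negative. For the zero path, $\|0\|_\delta$ is thus a sum of independent terms with total mean at most $-c\delta^{-2/3}$ and total variance $O(\delta^{-1/3})$. Hence $\|0\|=-\infty$ and $\pi_*\not\equiv0$. The slope of $\psi$ is bounded above and below, so the Hausdorff distance is comparable to $n^{2/3}\max|\pi_n|$.

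Let $\cL^*$ be the supremum of $\cL(0,s_-;x,s)^+$ over $x\in\R$ and $s\in(s_-,s_+]$. Inequality \eqref{e:star} below gives
\[
\cX\le f(s_+)\cL(0,s_-;0,s_+)+C\cL^*.
\]
Harris's inequality for $\Pi$ passes to the limit by Theorem \ref{t:DV}. So the decreasing events $\{\cL^*\le z_0\}$ and $\{\cL(0,s_-;0,s_+)\le-z\}$ are positively correlated. The first has positive probability for some $z_0$, and the second for every $z$. Thus $\cX$ is unbounded below.\qed

\section{Proofs of some of the earlier statements}\label{s:es}

\subsection{Proof of Lemma \ref{l:eigen}}
We work in unscaled coordinates, in a strip of height $\ell$. Let $\E_*$ denote expectation when $\sN$ has rate $\rho$ to the left of $0$ and rate $\rho'$ to the right. We claim that, for $F\ge0$,
\begin{equation}\label{e:tilt}
\E_*\big[F(\sN',\Pi')\,(\rho'/\rho)^{J_0}\big]=e^{\ell(1/\rho-1/\rho')}\,\E_*F(\sN,\Pi).
\end{equation}
We may assume that $F$ depends only on points to the left of some $p>0$. The dynamics there is determined by $\sN$ and $\Pi$ to the left of $p$, together with the crossing heights at $p$. These heights are independent of the other data, and are Poisson of rate $1/\rho'$ by Theorem \ref{t:burke}. Relative to the model with constant rate $\rho$, these data therefore have density
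\[
(\rho'/\rho)^{\sN[0,p)-J_p}\,e^{-(\rho'-\rho)p}\,e^{\ell(1/\rho-1/\rho')}.
\]
Conservation of particles gives $\sN[0,p)-J_p=\sN'[0,p)-J_0$. Applying Theorem \ref{t:burke} at rate $\rho$ yields \eqref{e:tilt}.

Let $\rho_i=e^{\theta_i/\sigma}$ and $\rho_i'=e^{\theta_i'/\sigma}$. The unscaled form of $U^\sigma$ is $\E_*\prod_i(\rho_i'/\rho_i)^{Y_i}$, with
\[
Y_i(H)=\sup_z\{H\circ\sN_1\circ\dots\circ\sN_{i-1}(z)-\sN_i(z-)\}.
\]
Since $G(x,0)=J_0-\sN_1'(x-)$, the variable $Y_1(H\circ\Pi)$ equals $J_0$ plus the value of $Y_1(H)$ computed with $\sN_1'$. For $i\ge2$, we may replace $\Pi\circ\sN_1$ by $\sN_1'\circ\Pi'$ in $Y_i$, by \eqref{e:swap}. So \eqref{e:tilt} moves the strip past the first line, at the price of a factor $e^{\ell(1/\rho_1-1/\rho_1')}$. Repeating this for the other lines removes the strip altogether.

It remains to recentre, with $\ell=\sigma^3\tau$. In the definition of $S^\sigma_\tau$, the origin of the top edge is at horizontal coordinate $\ell$. Move to $\ell$ both the point where the rates change and the point where the $\sN_i$ vanish. This adds $\sN_i[0,\ell)$ to $Y_i$ and changes the law by the density $\prod_i(\rho_i/\rho_i')^{\sN_i[0,\ell)}e^{(\rho_i'-\rho_i)\ell}$. The net effect is the factor $\prod_ie^{(\rho_i'-\rho_i)\ell}$. Subtracting $2\ell$ from the heights contributes $\prod_ie^{-2\ell v_i/\sigma}$. The product of all these factors is the one stated.\qed

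\subsection{Proof of Lemma \ref{l:kick}}
Normalize so that $\sup H=0$, and put $p=R^2=\sigma^{0.001}$. Let $\Psi(B)$ be $e^{v\cdot Y(H)}$ with all the variables $z_l$ restricted to be at most $p$. By \eqref{e:Xi} and Jensen's inequality, $U(H)\ge e^{-CR}$ and $\E e^{2v\cdot Y}\le e^{CR}$. If the restriction changes $Y_i$, then
\[
\sup_{z>p}\{B_{i-1}(z)-B_i(z-)\}\ge-aR-\Xi-\max_{[-R,R]}|B_i|,
\]
an event of probability at most $e^{-cp}$. So $U(H)=(1+O(e^{-cp}))\,\E\Psi(B)$.

The functional $\Psi$ is convex in the lines on $[-p,p]$, and $\log\Psi$ is Lipschitz for the supremum norm. Let $B^{(1)}$ and $B^{(2)}$ be the lines with parameters $\sigma_1$ and $\sigma_2$. By symmetry, it is enough to prove that
\begin{equation}\label{e:cx}
\E\Psi(B^{(2)})\le\big(1+O(\sigma^{-1.64})\big)\,\E\Psi(B^{(1)}).
\end{equation}
We shall build from $B^{(2)}$ a near copy of $B^{(1)}$ whose conditional mean is almost $B^{(2)}$.

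Divide $[-p,0]$ and $[0,p]$, on each line, into cells of length of order $\sigma^{-0.1}$. There are $O(\sigma^{0.101})$ cells. In a given cell, the Poisson counts for the two parameters have means $\mu_1,\mu_2$ of order $\sigma^{1.9}$. The ratio $\beta=\sqrt{\mu_1/\mu_2}$ satisfies
\[
\beta=1+O(\sigma^{-1.6}),\qquad \beta/\sigma_1=(1+O(\sigma^{-2.6}))/\sigma_2 .
\]

\emph{The counts.} Let $n_2$ be the count of $B^{(2)}$ in the cell, and suppose that $|n_2-\mu_2|\le p\sqrt{\mu_2}$. Let $k_0$ be the integer nearest to $\mu_2-\mu_1$, and put
\[
d=\mu_1+\beta(n_2-\mu_2)-(n_2-k_0),\qquad\text{so that }|d|\le\tfrac12+o(1).
\]
Set $n_1=n_2-k_0+\eta$, where $\eta\in\{-1,0,1\}$ has conditional probabilities $\frac13+\frac12\eta d$. Then
\[
\E[n_1\mid n_2]=\mu_1+\beta(n_2-\mu_2).
\]

By Stirling's formula, a Poisson variable of mean $\mu$ takes an integer value $\mu+t\sqrt\mu$, with $|t|\le3p$, with probability
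\begin{equation}\label{e:stir}
\frac{e^{-t^2/2}}{\sqrt{2\pi\mu}}\Big(1+\frac{t^3-3t}{6\sqrt\mu}+O\Big(\frac{p^6}\mu\Big)\Big).
\end{equation}
A value $n_1=\mu_1+t\sqrt{\mu_1}$ arises from at most three values of $n_2$. Their standardized coordinates are $t+(d_0-\beta\eta)/\sqrt{\mu_1}$, where $d_0$ is the value of $d$ corresponding to $\eta=0$. The three transition probabilities are $\frac13+\frac12\eta(d_0-(\beta-1)\eta)$. They sum to $2-\beta$, and the sum of $d_0-\beta\eta$ against them is $2d_0(1-\beta)$.

Substitute these in \eqref{e:stir}, and note that $\beta(2-\beta)=1+O(\sigma^{-3.2})$. We find that the sub-probability law of $n_1$ is at most $1+O(p^6/\mu_1)$ times the Poisson law of mean $\mu_1$. Over all cells, the factor is $1+O(\sigma^{-1.79})$.

\emph{The points.} In each cell, obtain $n_1$ points from the $n_2$ given ones by uniform thinning or by adding independent uniform points. Use them to form lines $\tilde B$ with parameter $\sigma_1$. If $\mathcal E_0$ is the event that all the counts $n_2$ are in the above range, then
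\[
\E[\Psi(\tilde B);\mathcal E_0]\le(1+O(\sigma^{-1.79}))\,\E\Psi(B^{(1)}).
\]

In each cell, write the counting function as its linear interpolation plus a bridge. Given $B^{(2)}$ and $n_1$, the new bridge has mean $\min(1,n_1/n_2)$ times the old one, and this factor is $1+O(\sigma^{-1.6})$. Let $\mathcal E\subset\mathcal E_0$ be the event that, in addition, all bridges of $B^{(2)}$ are bounded by $p\sqrt{\mu_2}$. On $\mathcal E$, the bridges contribute
\[
O\big(\sigma^{-1.6}p\sqrt{\mu_2}/\sigma\big)=O(\sigma^{-1.649})
\]
to the supremum norm of $\E[\tilde B\mid B^{(2)}]-B^{(2)}$. The linear parts contribute less. Indeed, the centred counts match up to the relative error in $\beta/\sigma_1$, and the drifts $2\sigma_i(e^{\theta/\sigma_i}-1)$ differ by $O(\sigma^{-2.6})$. By Jensen's inequality,
\[
\E[\Psi(B^{(2)});\mathcal E]\le(1+O(\sigma^{-1.649}))\,\E[\Psi(\tilde B);\mathcal E].
\]

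Finally, $\P(\mathcal E^c)\le e^{-cp^2}$ by Poisson tails and the Dvoretzky--Kiefer--Wolfowitz inequality. Moreover $\E\Psi(B^{(2)})^2\le e^{Cp}$ and $\E\Psi(B^{(1)})\ge e^{-Cp}$. By Cauchy--Schwarz the contribution of $\mathcal E^c$ is negligible, and \eqref{e:cx} follows.\qed

\subsection{Proof of Lemma \ref{l:limit}}
Let $J=[s,t]$ have dyadic endpoints. By summation by parts and the reverse triangle inequality, every weighted sum over a dyadic subdivision of $J$ is at most
\begin{equation}\label{e:star}
f(t)\,\cL(\pi(s),s;\pi(t),t)+(f(s)-f(t))\sup_{s<u\le t}\cL(\pi(s),s;\pi(u),u)^+ .
\end{equation}

(1) By \eqref{e:shape} and \eqref{e:star}, we have $\|\pi\|_{\delta'}\le\|\pi\|_\delta+C\delta^{1/4}$ for $\delta'<\delta$, where $C$ depends on $\cL$ and $\max|\pi|$. The same holds over each $J$. So the limits exist, and they are additive in $J$.

(2) Let $\e_m=2^{-m}(s_+-s_-)$ and $J_m=[s_+-\e_m,s_+-\e_{m+1}]$. Both $\|\pi\|_{J_m}$ and $\|\pi\|_{[s_+-\e_m,s_+]}$ are at most $C\e_m^{1/4}$. This gives the second assertion. Since $\|\pi\|$ is finite, it also gives $\|\pi\|_{J_m}\to0$. Splitting $J_m$ at a dyadic time $u$ and using \eqref{e:star}, we find
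\[
\|\pi\|_{J_m}\le C\e_m^{1/4}-c\,\big(\pi(u)-\pi(s_+-\e_m)\big)^2/\e_m .
\]
So $\pi$ oscillates by $o(\e_m^{1/2})$ on $J_m$. Summing over $m$ gives the first assertion.

(3) By \eqref{e:star} and \eqref{e:shape}, $\E\cX^+<\infty$. Let $g\in\cP$ be piecewise linear with dyadic breakpoints, and put
\[
\mathcal J(\pi)=\int fg'\,d\pi,\qquad \cX_t=\sup_{\pi\in\cP}\{\|\pi\|+2t\mathcal J(\pi)\}.
\]
The integral is defined by parts on each linear piece of $g$. Shear $\cL$ by $tg$ on each such piece. This preserves its law, and $\pi\mapsto\pi+tg$ preserves $\cP$. It follows that $\cX_t$ has the law of $\cX+t^2\int fg'^2$.

For fixed $z$, the function $t\mapsto\max(\cX_t,-z)$ is convex. Its second difference at $0$, with step $t$, is thus nonnegative, and it has mean $O(t^2)$. On $\{\cX>-z\}$, this difference is at least $2t|\mathcal J(\pi_1)-\mathcal J(\pi_2)|$ for any two maximizers $\pi_1,\pi_2$. Letting $t\to0$ and $z\to\infty$ shows that $\mathcal J(\pi_1)=\mathcal J(\pi_2)$ almost surely. Such $g$ are spanned by a countable family, so this holds for all of them at once.

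Let $d=\pi_1-\pi_2$. The functional $g\mapsto\int fg'\,dd$ vanishes whenever $g(s_\pm)=0$ and $\int s^{-5/3}g=0$. Hence $(fd')'=\beta s^{-5/3}$ in the sense of distributions, for some constant $\beta$. So $d$ is smooth, and
\[
\int fd'^2=-\beta\int s^{-5/3}d=0 .
\]
Therefore $d\equiv0$.\qed

\end{document}
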